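\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[The Bethe--Sommerfeld problem in a planar magnetic field]{The Bethe--Sommerfeld problem for planar magnetic fields of non-zero mean}
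\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the number of spectral gaps of two-dimensional Schr\"odinger operators whose magnetic field has non-zero mean. A constant field gives infinitely many. We first obtain the asymptotics of the high band functions of the Iwatsuka Hamiltonian, uniformly in the frequency. We deduce that every non-trivial continuous perturbation of a constant field, translation invariant and supported in a strip, leaves only finitely many gaps. This includes the case of zero added flux, left open by Exner and Kova\v{r}\'{\i}k. We also characterize, by a congruence modulo $4$, the smooth positive periodic fields of one variable that have infinitely many gaps. We then consider doubly periodic fields $\bar B+\varepsilon B_1$ of rational flux, with a bounded periodic electric potential. For every smooth $B_1\neq0$ of zero mean, the number of gaps is finite for all $\varepsilon$ outside a locally finite set, and hence for all small $\varepsilon\neq0$. Non-zero exceptional values do occur.
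\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and motivation}

Let $B$ be a bounded magnetic field on $\R^2$, let $A$ satisfy $\curl A=B$, and let $V$ be a bounded real function. This article is about the spectral gaps of
$$H_0:=(-i\nabla-A)^2\quad\text{and}\quad H:=H_0+V$$
in $L^2(\R^2)$. By a gap we mean a bounded component of the real resolvent set.

The Bethe--Sommerfeld conjecture predicts finitely many gaps for periodic operators in dimension at least two. In the plane it was proved in \cite{PoSk,DaTr} for $A=0$, and in \cite{Mo,Ka} for periodic $A$. The results of \cite{Pa,PaSo} cover all dimensions. However, a periodic $A$ forces $B$ to have zero mean. For fields of non-zero mean the conjecture cannot hold without exception: if $B$ is constant and $\|V\|_\infty<|B|$, there is a gap between any two consecutive Landau levels. In dimension three a constant field leaves one direction free, and finiteness is known under a rationality condition \cite{El}. The plane has no such direction.

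One is thus led to ask whether infinitely many Landau gaps survive when a constant field is periodically modulated. First order computations in the physics literature \cite{PeVa} do not decide this. They give bands whose widths grow with the index, but which also oscillate and come back to zero infinitely often. We know of no earlier proof of finiteness for a planar periodic field of non-zero mean.

The same question arises for the Iwatsuka Hamiltonian \cite{Iw}, where $B(x,y)=b(x)$. If $b$ has distinct positive limits $b_\pm$ at $\pm\infty$, the $n$-th band joins $(2n-1)b_-$ to $(2n-1)b_+$, so the high bands overlap. Equal limits give no such information; see \cite{Ma} for recent work on the spectral type in that case. Exner and Kova\v{r}\'{\i}k \cite{ExKo} considered fields equal to a constant $b_+$ outside a compact set. They proved that the number of gaps is finite when $\int(b-b_+)\neq0$, and the case $\int(b-b_+)=0$ was left open.

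\emph{Fibers and counting functions.} For fields of one variable we always assume
\begin{equation}\label{hyp}
b\in L^\infty(\R),\qquad b\geq b_0>0\ \text{ outside a compact set}.
\end{equation}
Put $a(x):=\int_0^xb$. The Fourier transform in $y$ turns $H_0$ into the direct integral of the operators
$$h(k):=-\partial_x^2+(a(x)-k)^2,\qquad k\in\R.$$
These have simple eigenvalues $E_1(k)<E_2(k)<\cdots$, continuous in $k$, and $\sigma(H_0)$ is the closure of $\bigcup_nE_n(\R)$. Set
$$N(E,k):=\#\{n:E_n(k)<E\},\qquad \osc N(E,\cdot):=\sup_kN(E,k)-\inf_kN(E,k).$$
By continuity, at least $\osc N(E,\cdot)$ band functions take the value $E$. To close the gaps it is therefore enough to show that $N(E,\cdot)$ is not constant.

\subsection{Description of the main results}

In Section \ref{S:band} we describe $E_n(k)$ as $n\to\infty$, uniformly in $k$ (Theorem \ref{T:band}). The result is expressed through the image $\rho$ of Lebesgue measure under $a$. A weaker version holds for all fields satisfying \eqref{hyp} (Proposition \ref{P:rough}).

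In Section \ref{S:iw} we apply this to the gaps of the Iwatsuka Hamiltonian. Theorem \ref{T:limit} shows that their number is finite if $b$ is non-constant, has a limit at one end, and is either continuous or non-negative. For such fields this settles the case left open in \cite{ExKo}, without any assumption on the support or on the rate of convergence. Theorem \ref{T:per} treats smooth positive periodic $b$. There are infinitely many gaps if and only if the harmonics present in $\rho$ are all congruent to $1$, or all congruent to $3$, modulo $4$.

Sections \ref{S:2d}--\ref{S:proof} deal with doubly periodic fields of rational flux and contain our main result, Theorem \ref{T:main}. Whatever the shape of a smooth periodic modulation, the Bethe--Sommerfeld conjecture holds for all its amplitudes outside a locally finite set. In particular, any sufficiently weak non-zero modulation closes all but finitely many Landau gaps. The proof shows that the high energy spectrum is governed by the measures $\rho$ of the Iwatsuka fields obtained by averaging $B$ along lattice directions.

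The proof of Theorem \ref{T:band} adapts the method of Miranda and Popoff \cite{MiPo}. They change variables around the well $a^{-1}(k)$ and use Hermite functions as quasi-modes. For fixed $n$ and $k\to\infty$ they find in this way that $E_n(k)$ is close to $(2n-1)b(a^{-1}(k))$. We make this comparison uniform in $n$, replacing their affine change of variables by a Liouville transformation as in \cite{Ol}. Several other ingredients are borrowed. The use of Fourier coefficients of the counting function goes back to \cite{DaTr}, and was combined with estimates of the spectral function in \cite{HeMo,Mo}. The numbers $c_j(\gamma)$ of Section \ref{S:2d} appear as wave invariants in inverse spectral theory \cite{Gu,EsRa}. In Section \ref{S:res} we use the gauge covariant parametrix of \cite{CoNe} and Pleijel's Tauberian argument \cite{Pl}.

Three cases are not decided here: doubly periodic fields of irrational flux, the exceptional amplitudes for fields that really depend on two variables, and the discontinuous sign-changing fields of Remark \ref{R:zigzag}.

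\section{Asymptotics of the high band functions}\label{S:band}

\begin{notation}
Let $\rho$ be the image of Lebesgue measure under $a$. By \eqref{hyp}, its mass on unit intervals is uniformly bounded. If $b>0$, it has the density $\rho(s)=1/b(a^{-1}(s))$. For $R>0$ put $w_R(s):=(R^2-s^2)_+^{1/2}$ and
$$\Lambda(R,k):=\frac2\pi\int_\R w_R(a(x)-k)\,\rd x=\frac2\pi(w_R*\rho)(k).$$
We write $\langle x\rangle:=(1+x^2)^{1/2}$. The notation $f\asymp g$ means that $f/g$ lies between two positive constants. In this section constants depend only on $b$.
\end{notation}

\begin{theorem}\label{T:band}
Assume that $b$ is smooth, that $\inf b>0$, and that $b,b',b''$ are bounded. Then, uniformly in $k\in\R$,
$$\Lambda\big(E_n(k)^{1/2},k\big)=2n-1+O(n^{-1/12}),\qquad n\to\infty.$$
\end{theorem}

\begin{remark}
The quotient $\Lambda(R,k)/R^2$ is a weighted mean of $1/(b\circ a^{-1})$ over $[k-R,k+R]$. Replacing this mean by the value at $k$ gives the leading term of \cite[Theorem 2.2]{MiPo}.
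\end{remark}

\begin{proposition}\label{P:rough}
Assume only \eqref{hyp}. Then, uniformly in $k\in\R$,
$$N(R^2,k)=\tfrac12\Lambda(R,k)+O(R^{1/3}),\qquad R\to\infty.$$
\end{proposition}

In particular $N(E,\cdot)$ is bounded for every $E$. So only finitely many bands meet a bounded interval, and there are finitely many gaps as soon as the spectrum contains a half-line.

\subsection{Reduction to the harmonic oscillator}

Let $b$ be as in Theorem \ref{T:band}. Fix $k$ and $R\geq1$, and write
$$\Lambda:=\Lambda(R,k),\quad q:=R^2-(a-k)^2,\quad x_k:=a^{-1}(k),\quad x_\pm:=a^{-1}(k\pm R).$$
Then $\Lambda\asymp R^2$. Define an increasing bijection $t:\R\to\R$ by
\begin{equation}\label{deft}
\int_{x_+}^x|q|^{1/2}=\int_{\sqrt\Lambda}^{t(x)}|\Lambda-\tau^2|^{1/2}\,\rd\tau .
\end{equation}
The definition of $\Lambda$ gives $t(x_\pm)=\pm\sqrt\Lambda$, and hence $(t')^2(\Lambda-t^2)=q$. We denote the Schwarzian derivative by $\{t,x\}:=(\log t')''-\frac12((\log t')')^2$.

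\begin{lemma}\label{L:liouville}
The map $t$ is smooth, $t'\asymp1$, and
$$|\{t,x\}|\leq C\big(\langle x-x_+\rangle^{-1}+\langle x-x_-\rangle^{-1}\big).$$
\end{lemma}

\begin{proof}
By symmetry we only consider $x\geq x_k$. Put $d:=x-x_+$, so that $d\geq-CR$. Then $-q=d\,f(d)$, with
$$f(d):=\beta(d)\,(R+a(x)-k),\qquad \beta(d):=\frac{a(x)-a(x_+)}{d}=\int_0^1b(x_++\tau d)\,\rd\tau .$$
We have $\beta\asymp1$ and $\beta',\beta''=O(\langle d\rangle^{-1})$; use the integral for $|d|\leq1$ and the quotient for $|d|\geq1$. The second factor of $f$ is $\asymp R+|d|$, and its first two derivatives are bounded. Thus
$$f\asymp R+|d|,\qquad |f'|+|f''|\leq Cf\,\langle d\rangle^{-1}.$$
Set $F(d):=\frac32\int_0^1\tau^{1/2}f(\tau d)^{1/2}\rd\tau$. Since $\tau\langle\tau d\rangle^{-1}\leq\langle d\rangle^{-1}$, we get
$$F\asymp(R+|d|)^{1/2},\qquad |F'|+|F''|\leq CF\,\langle d\rangle^{-1}.$$
The smooth function $\zeta:=d\,F^{2/3}$ satisfies $\frac23|\zeta|^{3/2}=\big|\int_{x_+}^x|q|^{1/2}\big|$, so that $\zeta'=f^{1/2}F^{-1/3}$. Therefore
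\begin{equation}\label{zeta}
|\zeta|\asymp|d|(R+|d|)^{1/3},\qquad\zeta'\asymp(R+|d|)^{1/3},\qquad\{\zeta,x\}=O(\langle d\rangle^{-1}).
\end{equation}

Because $\int_{x_-}^{x_k}q^{1/2}\asymp\Lambda$, there is $c>0$ such that $t(x)\geq-(1-c)\sqrt\Lambda$ for $x\geq x_k$. On this range of $t$, apply the same construction to $\Lambda-t^2$, with $d_0:=t-\sqrt\Lambda$ and $f_0:=t+\sqrt\Lambda\asymp R+|d_0|$. It gives a function $\zeta_0(t)$ that obeys \eqref{zeta} with $d_0$ in place of $d$.

By \eqref{deft} we have $\zeta=\zeta_0\circ t$. Hence $t$ is smooth, $|d_0|\asymp|d|$, and $t'=\zeta'/\zeta_0'\asymp1$. The chain rule $\{\zeta,x\}=\{\zeta_0,t\}(t')^2+\{t,x\}$ gives the last assertion.
\end{proof}

For $u(x)=t'(x)^{-1/2}v(t(x))$, a direct computation gives
\begin{equation}\label{conj}
(h(k)-R^2)u=(t')^{3/2}\,(h_{\rm osc}+W-\Lambda)v,
\end{equation}
where $h_{\rm osc}:=-\partial_t^2+t^2$ and $W(t(x)):=\{t,x\}/(2t'(x)^2)$. By the lemma,
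\begin{equation}\label{Wbound}
\|W\|_{L^\infty}+\|W\|_{L^2}\leq C.
\end{equation}

\subsection{Hermite quasi-modes and proof of Theorem \ref{T:band}}

Comparing $(a-k)^2$ with multiples of $(x-x_k)^2$ gives $E_n(k)\asymp n$. Take $R^2=E_n(k)$, and let $u$ be the corresponding eigenfunction. Then $v$ is in $L^2$ and has $n-1$ zeros. By \eqref{conj} we get $\Lambda=\lambda(1)$, where $\lambda(s)$ denotes the $n$-th eigenvalue of $h_{\rm osc}+sW$, $0\leq s\leq1$.

The normalized Hermite functions $\Psi_m$, $m\geq1$, satisfy $\|\Psi_m\|_\infty\leq Cm^{-1/12}$ (see \cite[Lemma 1.5.2]{Th}). By \eqref{Wbound}, they are quasi-modes:
$$\|W\Psi_m\|\leq Cm^{-1/12}.$$
Let $v_s$ be a normalized eigenfunction for $\lambda(s)$. Put $K:=2\|W\|_\infty+1$, and let $\Pi$ be the projection onto the $\Psi_m$ with $|2m-1-\lambda(s)|\leq K$. These indices are $n+O(1)$. From $(h_{\rm osc}-\lambda(s))v_s=-sWv_s$ we obtain $\|(1-\Pi)v_s\|\leq\|W\|_\infty/K\leq\frac12$. Therefore
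$$\tfrac12\dist(\lambda(s),2\N-1)\leq\|(h_{\rm osc}-\lambda(s))\Pi v_s\|\leq\|W\Pi\|\leq Cn^{-1/12}.$$
Since $\lambda$ is continuous and $\lambda(0)=2n-1$, the theorem follows. \qed

\subsection{Proof of Proposition \ref{P:rough}}

Keep the notation $q=R^2-(a-k)^2$. Let $I$ be the convex hull of $\{q>0\}$, and let $p:=\max(q,R^{2/3})^{1/2}$. By \eqref{hyp} there is $X$ such that, for $|x|\geq X$, we have $b(x)\geq b_0$ and $a(x')\leq a(x)\leq a(x'')$ whenever $x'\leq x\leq x''$. Then $q\geq0$ on $I\setminus[-X,X]$. We claim that
\begin{equation}\label{twobounds}
\big|\{x\in I:q(x)\leq2R^{2/3}\}\big|\leq C,\qquad\int_I\frac{|p'|}{p}\leq CR^{1/3}.
\end{equation}
For the first bound, note that $0\leq q\leq2R^{2/3}$ implies $0\leq R-|a-k|\leq2R^{-1/3}$, and use $b\geq b_0$ outside $[-X,X]$. For the second, $|p'|/p$ equals $|b||a-k|/q$ on $\{q>R^{2/3}\}$ and vanishes almost everywhere else. The interval $[-X,X]$ contributes $O(R^{1/3})$. The rest contributes $O(\log R)$, by the substitution $s=a(x)$.

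For a solution of $u''+p^2u=0$, the Pr\"ufer angle defined by $\tan\theta=pu/u'$ satisfies $\theta'=p+\frac{p'}{2p}\sin2\theta$. So on any interval $I'\subset I$, the number of negative Dirichlet or Neumann eigenvalues of $-\partial_x^2-p^2$ is
\begin{equation}\label{prufer}
\frac1\pi\int_{I'}p+O\Big(1+\int_{I'}\frac{|p'|}p\Big).
\end{equation}
By \eqref{twobounds}, $\frac1\pi\int_Ip=\frac12\Lambda(R,k)+O(R^{1/3})$. Since $q\leq p^2$ on $I$ and $q\leq0$ outside $I$, Neumann bracketing gives the upper bound.

For the lower bound, use Dirichlet bracketing on those components of $\{q>R^{2/3}\}$ that meet $\{q>2R^{2/3}\}$. On each of them $q=p^2$ and $\int|p'|/p\geq\log2$, so their number is $O(R^{1/3})$. They cover $I$ up to a set of bounded measure on which $p\leq\sqrt2R^{1/3}$. Summing \eqref{prufer} over these components ends the proof. \qed

\section{Gaps of the Iwatsuka Hamiltonian}\label{S:iw}

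With the convention $\hat f(\omega)=\int e^{-i\omega s}f(s)\,\rd s$, we have
\begin{equation}\label{what}
\hat w_R(\omega)=\pi R\,J_1(R|\omega|)/|\omega|.
\end{equation}
Hankel's expansion of the Bessel function reads
\begin{equation}\label{hankel}
J_1(r)=\Big(\frac2{\pi r}\Big)^{1/2}\operatorname{Re}\big(e^{i(r-3\pi/4)}(1+\alpha(r))\big),
\end{equation}
where $\alpha^{(j)}(r)=O(r^{-1-j})$ as $r\to\infty$, for all $j\geq0$.

\subsection{Fields with a limit at one end}

\begin{theorem}\label{T:limit}
Assume \eqref{hyp}, that $b(x)\to b_+$ as $x\to+\infty$, and that $\rho\neq b_+^{-1}\rd s$. Then there are $c,E_*>0$ such that
$$\osc N(E,\cdot)\geq cE^{1/4},\qquad E\geq E_*.$$
In particular, $\sigma(H_0)$ has finitely many gaps. The condition on $\rho$ holds whenever $b$ is not almost everywhere constant and is either continuous or non-negative.
\end{theorem}

\begin{proof}
Put $\mu:=\rho-b_+^{-1}\rd s$. Then $|\mu|([s,s+1])$ is bounded, and tends to $0$ as $s\to+\infty$. Since $\mu\neq0$, it is not a polynomial, so its Fourier transform is not supported at the origin. Hence there is $\psi$ with $\hat\psi\in C_0^\infty(\R\setminus\{0\})$ and $\int\psi\,\rd\mu\neq0$. Define a Schwartz function $\varphi$ by
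$$\hat\psi(\omega)=(\pi/2)^{1/2}|\omega|^{-3/2}e^{-\frac{3\pi i}4\operatorname{sgn}\omega}\hat\varphi(\omega).$$
By \eqref{what} and \eqref{hankel},
$$(w_R*\varphi)(s-R)=R^{1/2}\big(\psi_R(s)+\tilde\psi_R(s-2R)\big),$$
where, as $R\to\infty$, $\psi_R$ tends to $\psi$ and $\tilde\psi_R$ stays bounded in the Schwartz space. The decay of $\mu$ at $+\infty$ gives $\int\tilde\psi_R(s-2R)\,\rd\mu(s)\to0$. Using $\int\varphi=0$ and Proposition \ref{P:rough}, we obtain
\begin{align*}
\int N(R^2,k)\varphi(k-R)\,\rd k&=\frac1\pi\int(w_R*\varphi)(s-R)\,\rd\mu(s)+O(R^{1/3})\\
&=\frac{R^{1/2}}\pi\Big(\int\psi\,\rd\mu+o(1)\Big).
\end{align*}
The modulus of the left side is at most $\|\varphi\|_{L^1}\osc N(R^2,\cdot)$. This proves the estimate.

Now suppose that $\rho=b_+^{-1}\rd s$. If $b\geq0$, then $a$ is strictly increasing, because $\rho$ has no atoms. Hence $a(x')-a(x)=b_+(x'-x)$, and $b$ is constant. If $b$ is continuous, the inequality $|a(I)|=b_+\rho(a(I))\geq b_+|I|$, valid for all intervals $I$, gives $|b|\geq b_+$. Then $b$ does not vanish, and we are back in the first case.
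\end{proof}

\begin{remark}\label{R:zigzag}
A discontinuous field that changes sign can have $\rho=b_+^{-1}\rd s$. For instance, take the values $3b_+,-3b_+,3b_+$ on three consecutive unit intervals, and $b_+$ elsewhere. Our argument gives no information on such fields.
\end{remark}

\subsection{Periodic fields}

We call a set $\cM\subset\N=\{1,2,\dots\}$ \emph{resonant} if there is $\vartheta\in\R$ such that $\cos(j\vartheta-3\pi/4)=0$ for all $j\in\cM$. The empty set is resonant.

\begin{lemma}\label{L:arith}
A non-empty set $\cM$ with greatest common divisor $d$ is resonant if and only if $\cM\subset d(1+4\Z)$ or $\cM\subset d(3+4\Z)$. If $\cM$ is not resonant, it has a finite subset $\cM_0$ such that
\begin{equation}\label{nonres}
\inf_{\vartheta\in\R}\max_{j\in\cM_0}|\cos(j\vartheta-3\pi/4)|>0.
\end{equation}
\end{lemma}

\begin{proof}
Resonance means that $j\vartheta\in\pi/4+\pi\Z$ for all $j\in\cM$. By B\'ezout's identity this forces $d\vartheta=\nu\pi/4$ with $\nu\in\Z$, and the condition becomes $\nu j/d\equiv1\pmod4$. This proves the first assertion. The second follows from the compactness of $\R/2\pi\Z$.
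\end{proof}

Let $b$ be positive and non-constant, with least period $L$, and put $\omega:=2\pi/a(L)$. Then $\rho$ has least period $a(L)$, and we write
$$\rho(s)=\sum_{j\in\Z}\rho_je^{ij\omega s},\qquad\cM(b):=\{j\geq1:\rho_j\neq0\}.$$
The set $\cM(b)$ has greatest common divisor $1$.

\begin{theorem}\label{T:per}
Let $b$ be smooth, positive, periodic and non-constant. Then $\sigma(H_0)$ has infinitely many gaps if and only if $\cM(b)\subset1+4\Z$ or $\cM(b)\subset3+4\Z$.
\end{theorem}

\begin{proof}
By \eqref{what},
\begin{equation}\label{Lamper}
\Lambda(R,k)=\rho_0R^2+2R\sum_{j\neq0}\rho_j\frac{J_1(|j|\omega R)}{|j|\omega}e^{ij\omega k}.
\end{equation}
Suppose that $\cM(b)$ is not resonant. By \eqref{hankel} and \eqref{nonres}, for every large $R$ one of the Fourier coefficients of $\Lambda(R,\cdot)$ with index in $\cM_0$ has modulus at least $cR^{1/2}$. By Proposition \ref{P:rough}, $N(R^2,\cdot)$ is then not constant. So the number of gaps is finite.

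Suppose now that $\cM(b)$ is resonant, with angle $\vartheta$. For large $\ell\in\N$, choose $R=(\vartheta+\pi\ell)/\omega+O(1/\ell)$ such that $\rho_0R^2$ is an even integer. Then $\cos(j\omega R-3\pi/4)=O(j/R)$ for $j\in\cM(b)$. Since $\sum|\rho_j|<\infty$, \eqref{hankel} and \eqref{Lamper} give
$$\Lambda(R,k)=\rho_0R^2+O(R^{-1/2}),\quad\text{uniformly in }k.$$
By Theorem \ref{T:band}, no band function takes the value $R^2$ if $\ell$ is large. The band functions are periodic and tend to infinity uniformly with $n$, so $\bigcup_nE_n(\R)$ is closed. Thus $R^2\notin\sigma(H_0)$. As the spectrum is unbounded, there are infinitely many gaps.
\end{proof}

\begin{remark}\label{R:examples}
Both cases occur. For $b(x)=1+\varepsilon\cos x$ with $0<\varepsilon<1$, one finds $\rho_j=(-1)^jJ_j(j\varepsilon)\neq0$ for all $j\geq1$, so there are finitely many gaps. On the other hand, define $a$ by Kepler's equation
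$$a(x)+\varepsilon\sin a(x)=x,\qquad0<\varepsilon<1.$$
Then $b=a'$ is positive, real analytic and $2\pi$-periodic, with mean $1$. Here $\rho(s)=1+\varepsilon\cos s$, so there are infinitely many gaps.
\end{remark}

\section{Doubly periodic fields}\label{S:2d}

From now on points of the plane are denoted by $\bx$. Let $B\in C^\infty(\R^2)$ and $V\in L^\infty(\R^2)$ be real and periodic with respect to a lattice $\Gamma$, with cell $\Omega$. We assume that the flux $\int_\Omega B$ belongs to $2\pi\mathbb{Q}$. After passing to a sublattice, we may and do suppose that
\begin{equation}\label{flux}
\int_\Omega B\in2\pi\Z.
\end{equation}

\begin{theorem}\label{T:main}
Let $\bar B$ be a constant with $\bar B|\Omega|\in2\pi\Z$. Let $B_1\neq0$ be smooth, real and $\Gamma$-periodic, with zero mean. Then there is a set $Z\subset\R$, finite in every bounded interval, with the following property. If $B=\bar B+\varepsilon B_1$ with $\varepsilon\notin Z$, then for every bounded real $\Gamma$-periodic $V$ the spectrum of $H$ has finitely many gaps.
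\end{theorem}

This will follow from an explicit criterion. For a primitive vector $\gamma=(\gamma_1,\gamma_2)\in\Gamma$, put $\bn:=(\gamma_2,-\gamma_1)/|\gamma|$ and $L_\gamma:=|\Omega|/|\gamma|$. Averaging along $\gamma$ gives an $L_\gamma$-periodic Iwatsuka field and its potential:
$$b_\gamma(s):=\int_0^1B(s\bn+\tau\gamma)\,\rd\tau,\qquad a_\gamma(s):=\int_0^sb_\gamma.$$
By \eqref{flux}, $s\mapsto|\gamma|a_\gamma(s)$ maps $\R/L_\gamma\Z$ to $\R/2\pi\Z$. Let $\rho_\gamma$ be the image of $\rd s/L_\gamma$ under this map, and set
$$c_j(\gamma):=\frac1{L_\gamma}\int_0^{L_\gamma}e^{ij|\gamma|a_\gamma(s)}\,\rd s,\qquad\cM_\gamma:=\{j\geq1:c_j(\gamma)\neq0\}.$$
The $c_j(\gamma)$ are the Fourier coefficients of $\rho_\gamma$. For a non-zero constant field, $\cM_\gamma$ is empty.

\begin{theorem}\label{T:crit}
Assume \eqref{flux}, and that $\cM_\gamma$ is not resonant for some primitive $\gamma\in\Gamma$. Then there are $c,E_*>0$ such that every $E\geq E_*$ belongs to at least $cE^{1/4}$ Floquet bands of $H$. In particular, $\sigma(H)$ has finitely many gaps.
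\end{theorem}

For example, it is enough that $c_1(\gamma)c_2(\gamma)\neq0$ for one $\gamma$.

\begin{corollary}\label{C:small}
Assume \eqref{flux}, and that $\min|b_\gamma|<\pi/|\Omega|$ for some primitive $\gamma$. Then $\cM_\gamma$ is not resonant, and $\sigma(H)$ has finitely many gaps.
\end{corollary}

\begin{remark}
If $B$ has zero mean, every $b_\gamma$ vanishes somewhere. So the corollary contains the Bethe--Sommerfeld theorem for smooth periodic vector potentials in the plane.
\end{remark}

\begin{remark}
The set $Z$ cannot in general be reduced to $\{0\}$. The second field of Remark \ref{R:examples} is non-constant, satisfies \eqref{flux} for $\Gamma=2\pi\Z\times\Z$, and has infinitely many gaps.
\end{remark}

These results are proved in Section \ref{S:proof}. The next section supplies the estimate that takes the place of Proposition \ref{P:rough}.

\section{A preliminary estimate of the spectral function}\label{S:res}

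In this section periodicity is not needed. We only assume that $A$ is smooth and that $B$ and $\nabla B$ are bounded. Let $e(\bx,\bx';E)$ be the kernel of the spectral projection of $H_0$ on $(-\infty,E)$. Put $r:=|\bx-\bx'|$, and let $\phi(\bx,\bx')$ be the integral of $A$ along the segment from $\bx'$ to $\bx$.

\begin{proposition}\label{P:kernel}
For every $r_0>0$, uniformly for $r\leq r_0$,
$$e(\bx,\bx';R^2)=e^{i\phi(\bx,\bx')}\,\frac{R\,J_1(Rr)}{2\pi r}+O(\log R),\qquad R\to\infty.$$
For $r=0$ the main term is read as $R^2/4\pi$.
\end{proposition}

Write $P_j:=-i\partial_j-A_j$. For $z\in\C\setminus[0,\infty)$ let $G=G(z):=(H_0-z)^{-1}$, and choose $\sqrt z$ so that $\kappa:=\operatorname{Im}\sqrt z>0$. By the diamagnetic inequality, the functions $u_\bx(z):=G(\cdot,\bx;z)$ are bounded in $L^2$, uniformly in $\bx$ and locally uniformly in $z$. By the spectral theorem, $\|u_\bx(\bar z)\|=\|u_\bx(z)\|$. If $K$ is a bounded operator, $GKG$ has the continuous kernel $\langle u_\bx(\bar z),Ku_{\bx'}(z)\rangle$, the scalar product being linear in its second argument.

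The free resolvent has the kernel $g_0(r;z)=\frac1{2\pi}K_0(-i\sqrt z\,r)$, which satisfies
\begin{equation}\label{free}
|g_0|\leq C(|z|^{1/2}r)^{-1/2}e^{-\kappa r},\qquad\partial_z(z\partial_zg_0)+\tfrac{r^2}4g_0=0.
\end{equation}
We will estimate the difference
$$f(\bx,\bx';z):=G(\bx,\bx';z)-e^{i\phi(\bx,\bx')}g_0(r;z).$$
Since $f(\bx,\bx';\bar z)=\overline{f(\bx',\bx;z)}$, bounds in the upper half-plane carry over to the lower one.

\begin{lemma}\label{L:far}
The function $f$ is holomorphic in $z$, continuous in $(\bx,\bx')$ including the diagonal, and bounded in $(\bx,\bx')$ locally uniformly in $z$. If $\kappa\geq1/8$, then
$$|f(\bx,\bx';z)|\leq C|z|^{-1/2}\kappa^{-2}.$$
\end{lemma}

\begin{proof}
Fix $\bx'$. We have $A-\nabla_\bx\phi=A'$, where
$$A'(\bx):=(\bx-\bx')^\perp\int_0^1\tau B(\bx'+\tau(\bx-\bx'))\,\rd\tau$$
and $\perp$ is the rotation by $\pi/2$. As $g_0$ is radial, $A'\cdot\nabla g_0=0$. Hence $S:=e^{i\phi}g_0$ satisfies
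$$(H_0-z)S=\delta_{\bx'}+T,\qquad T:=e^{i\phi}\big(|A'|^2+i\operatorname{div}A'\big)g_0,$$
and $|T|\leq C(r+r^2)|g_0|$. Both $S$ and $T$ are in $L^2$, and $H_0$ is essentially self-adjoint on $C_0^\infty$. Thus $S=u_{\bx'}(z)+GT$, that is,
$$f=-\langle u_\bx(\bar z),T\rangle.$$
This gives the first assertions.

Let $\kappa\geq1/8$ and put $D:=|z|^{1/2}\kappa$. Then $\dist(z,[0,\infty))\geq D\geq1/64$. By \eqref{free}, $\|S\|^2\leq C/D$ and $\|T\|^2\leq C/(D\kappa^2)$. Consequently $\|u_{\bx'}(z)\|\leq\|S\|+\|T\|/D\leq CD^{-1/2}$ for all $\bx'$, and $|f|\leq C/(D\kappa)$.
\end{proof}

Near the energy $R^2$ this lemma only reaches imaginary parts of order $R$. To come closer to the spectrum, we show that $G$ almost satisfies the differential equation in \eqref{free}.

\begin{lemma}\label{L:near}
Let $R$ be large and $z=R^2+i\eta$, with $1\leq\eta\leq R$. Then
$$\sup_{r\leq r_0}|f(\bx,\bx';z)|\leq C/\eta,\qquad\sup_\bx\|u_\bx(z)\|^2\leq C/\eta.$$
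\end{lemma}

\begin{proof}
For $\xi\in\R^2$ we have $e^{i\xi\cdot\bx}Ge^{-i\xi\cdot\bx}=(H_0-2\xi\cdot P+|\xi|^2-z)^{-1}$. Taking the Laplacian in $\xi$ at $\xi=0$, we find that $r^2G(\bx,\bx';z)$ is the kernel of
$$4G^2-8\sum_jGP_jGP_jG.$$
Next, we have
$$[P_1,H_0]=i(BP_2+P_2B),\qquad[P_2,H_0]=-i(BP_1+P_1B),$$
first on the core $C_0^\infty$, and then as forms on the domain of $H_0$. It follows that
$$\sum_jP_jGP_j=H_0G+K,\qquad K:=\sum_jP_jG[P_j,H_0]G.$$
The spectral theorem gives $\|G\|\leq1/\eta$, $\|P_jG\|\leq CR/\eta$ and $\|P_jGP_l\|\leq CR^2/\eta$. Hence $\|K\|\leq CR^2/\eta^2$. Now $H_0G^3=G^2+zG^3$, $G^2=\partial_zG$ and $2G^3=\partial_z^2G$. Together with \eqref{free}, these identities give
\begin{equation}\label{ode}
\partial_z(z\partial_zf)+\tfrac{r^2}4f=-2\langle u_\bx(\bar z),Ku_{\bx'}(z)\rangle
\end{equation}
for $r>0$, and by continuity for $r=0$.

Put $\Phi(\eta):=\sup_{r\leq r_0}|f(\bx,\bx';R^2+i\eta)|$. Restrict the identity $G(z)-G(\bar z)=2i\eta\,G(z)G(\bar z)$ to the diagonal. Since $\operatorname{Im}g_0(0^+;z)=(\pi-\arg z)/4\pi$, we get
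\begin{equation}\label{diag}
\eta\|u_\bx(z)\|^2\leq\tfrac14+\Phi(\eta).
\end{equation}
So the right side of \eqref{ode} is at most $CR^2\eta^{-3}(1+\Phi(\eta))$ in modulus.

By Lemma \ref{L:far}, $f=O(1/R)$ on the disc of radius $R/2$ about $R^2+iR$. By Cauchy's inequality, $\partial_zf=O(1/R^2)$ at its center. Integrate \eqref{ode} twice, downwards from this point. As $|z|\asymp R^2$, we obtain
\begin{align*}
\Phi(\eta)&\leq\frac CR+C\int_\eta^R\tau\Big(\frac{\Phi(\tau)}{R^2}+\frac{1+\Phi(\tau)}{\tau^3}\Big)\rd\tau\\
&\leq\frac C\eta+C\int_\eta^R\Big(\frac\tau{R^2}+\frac1{\tau^2}\Big)\Phi(\tau)\,\rd\tau .
\end{align*}
The last weight has integral at most $2$ over $[1,R]$. Gronwall's lemma gives $\Phi(\eta)\leq C/\eta$, and \eqref{diag} gives the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:kernel}]
Let $E=R^2$. Let $\mathcal C$ be the path that goes vertically from $E+i$ to $E+iE$, then counterclockwise along $|z|=\sqrt2E$ to $E-iE$, and then vertically to $E-i$. Set
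$$\cL g:=\frac1{2\pi i}\int_{\mathcal C}g(z)\,\rd z+\frac{g(E+i)+g(E-i)}{2\pi}.$$
By Lemmas \ref{L:far} and \ref{L:near},
\begin{equation}\label{Lf}
|\cL f|\leq C\Big(1+\int_1^R\frac{\rd\eta}\eta+\int_R^E\frac{R\,\rd\eta}{\eta^2}+\frac E{R^3}\Big)\leq C\log R.
\end{equation}
The functional $\cL$ vanishes on constants. Let $\lambda\geq0$ and $\tau:=E-\lambda\neq0$. Closing the path by the segment from $E-i$ to $E+i$, we find
$$\cL\Big[\frac1{z-\lambda}\Big]=\mathbf 1_{\lambda<E}-\frac1\pi\Big(\arctan\frac1\tau-\frac\tau{1+\tau^2}\Big)=\mathbf 1_{\lambda<E}+O\Big(\frac1{1+\tau^2}\Big).$$
The last form also holds for $\tau=0$.

The free spectral function is $e_0(r;\lambda)=\sqrt\lambda\,J_1(r\sqrt\lambda)/(2\pi r)$, and $|\partial_\lambda e_0|\leq1/4\pi$. Let $\nu$ be the complex measure on $[0,\infty)$ with distribution function $e(\bx,\bx';\lambda)-e^{i\phi}e_0(r;\lambda)$. By the Cauchy--Schwarz inequality and Lemma \ref{L:near},
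$$\int\frac{\rd|\nu|(\lambda)}{1+(\lambda-E)^2}\leq\|u_\bx(E+i)\|\,\|u_{\bx'}(E+i)\|+\tfrac14\leq C.$$
Apply $\cL$ to the absolutely convergent representation
$$f(z)-f(-1)=\int\Big(\frac1{\lambda-z}-\frac1{\lambda+1}\Big)\rd\nu(\lambda).$$
This gives $\cL f=-\nu([0,E))+O(1)$, and \eqref{Lf} ends the proof.
\end{proof}

\section{Proof of the results on doubly periodic fields}\label{S:proof}

\subsection{Floquet decomposition}

We recall the standard construction \cite{Za}. For $m\in\Gamma$, choose a real function $\chi_m$ with $\nabla\chi_m=A(\cdot+m)-A$. The magnetic translations
$$(U_mu)(\bx):=e^{-i\chi_m(\bx)}u(\bx+m)$$
commute with $H_0$ and $H$. By \eqref{flux}, the additive constants in the $\chi_m$ can be chosen so that $m\mapsto U_m$ is a representation of $\Gamma$. Then $H$ is the direct integral over the dual torus, with normalized measure $\rd\theta$, of its realizations on functions satisfying $U_mu=e^{i\theta\cdot m}u$.

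These fibers have compact resolvent, and their eigenvalues are continuous in $\theta$. The ranges of the eigenvalues are the Floquet bands. Their union is $\sigma(H)$, and only finitely many of them meet a bounded interval.

Let $N(E,\theta)$ and $N_0(E,\theta)$ count the eigenvalues below $E$ of the fibers of $H$ and $H_0$. As before, $E$ belongs to at least $\osc N(E,\cdot)$ bands of $H$. Expanding the spectral function in Floquet eigenfunctions gives
\begin{equation}\label{floquet}
\int e^{i\theta\cdot m}N_0(E,\theta)\,\rd\theta=\int_\Omega e^{-i\chi_m(\bx)}e(\bx+m,\bx;E)\,\rd\bx,\qquad m\in\Gamma.
\end{equation}

\subsection{Proof of Theorem \ref{T:crit}}

Let $E=R^2$ and $v:=\|V\|_\infty$. By the min-max principle, both $N(E,\theta)$ and $N_0(E,\theta)$ lie between $N_0(E-v,\theta)$ and $N_0(E+v,\theta)$. Formula \eqref{floquet} with $m=0$ and Proposition \ref{P:kernel} therefore give
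\begin{equation}\label{removeV}
\int|N(E,\theta)-N_0(E,\theta)|\,\rd\theta=O(\log R).
\end{equation}

Now take $m=j\gamma$ with $j\geq1$, and put $\psi(\bx):=\phi(\bx+m,\bx)-\chi_m(\bx)$. Then
\begin{align*}
\nabla\psi(\bx)&=\int_0^1\big(\nabla(m\cdot A)-(m\cdot\nabla)A\big)(\bx+\tau m)\,\rd\tau\\
&=(m_2,-m_1)\int_0^1B(\bx+\tau m)\,\rd\tau=j|\gamma|\,b_\gamma(\bx\cdot\bn)\,\bn.
\end{align*}
Hence $\psi(\bx)=j|\gamma|a_\gamma(\bx\cdot\bn)$ up to a real constant, and $|\int_\Omega e^{i\psi}|=|\Omega|\,|c_j(\gamma)|$. Combining Proposition \ref{P:kernel} with \eqref{floquet}, \eqref{removeV} and \eqref{hankel}, we get for each fixed $j$
\begin{align*}
\osc N(E,\cdot)&\geq\Big|\int e^{ij\theta\cdot\gamma}N(E,\theta)\,\rd\theta\Big|\\
&=\frac{|\Omega|\,|c_j(\gamma)|}{\sqrt2\,(\pi j|\gamma|)^{3/2}}\,R^{1/2}\,\big|\cos(j|\gamma|R-3\pi/4)\big|+O(\log R).
\end{align*}
Take the maximum over the finite set $\cM_0\subset\cM_\gamma$ of Lemma \ref{L:arith}. By \eqref{nonres}, $\osc N(E,\cdot)\geq cR^{1/2}$ for all large $R$. \qed

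\subsection{Proof of Corollary \ref{C:small}}

Suppose that $\cM_\gamma$ is resonant. By Lemma \ref{L:arith}, there is $d\in\N$ such that all elements of $\cM_\gamma$ are odd multiples of $d$. Translation by $\pi/d$ then changes the sign of every Fourier coefficient of $\rho_\gamma$ with non-zero index. So $\rho_\gamma$ and its translate add up to twice the uniform probability measure on $\R/2\pi\Z$. As both are positive, $\rho_\gamma$ has a density bounded by $1/\pi$. For every interval $I$ of length at most $L_\gamma$, this gives
$$\frac{|I|}{L_\gamma}\leq\frac{|\gamma|\,|a_\gamma(I)|}\pi.$$
Shrinking $I$ to a point, we get $|b_\gamma|\geq\pi/|\Omega|$ everywhere, against the hypothesis. So $\cM_\gamma$ is not resonant, and Theorem \ref{T:crit} applies. \qed

\subsection{Proof of Theorem \ref{T:main}}

The function $B_1$ has a non-zero Fourier coefficient at some vector $\xi\neq0$ of the dual lattice. Choose a primitive $\gamma\in\Gamma$ orthogonal to $\xi$. Then the average $b_{1,\gamma}$ of $B_1$ along $\gamma$ is non-zero at some point $s_0$. For $\varepsilon_*:=-\bar B/b_{1,\gamma}(s_0)$, the averaged field $\bar B+\varepsilon_*b_{1,\gamma}$ vanishes at $s_0$.

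Write $c_j(\gamma;\varepsilon)$ for the coefficients of the field $\bar B+\varepsilon B_1$. By Corollary \ref{C:small} and Lemma \ref{L:arith}, there is a finite non-resonant set $\cM_0$ such that
$$Q(\varepsilon):=\prod_{j\in\cM_0}c_j(\gamma;\varepsilon)$$
does not vanish at $\varepsilon_*$. The function $Q$ is entire, because $a_\gamma$ is affine in $\varepsilon$. So the set $Z$ of its real zeros is locally finite. For $\varepsilon\notin Z$, the set $\cM_\gamma$ contains $\cM_0$ and is therefore not resonant. Theorem \ref{T:crit} gives the conclusion. \qed

\end{document}
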